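\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbf G}
\newcommand{\HH}{\mathbf H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\hol}{\mathfrak{hol}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\Mf}{\mathcal M^{\mathrm{full}}}
\newcommand{\Met}{\mathrm{Met}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}

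\begin{document}
\title{Generic Metrics for Instantons\\ with Arbitrary Structure Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The generic metrics theorem of Freed and Uhlenbeck is extended from $SU(2)$ and
$SO(3)$ to all compact structure groups.

First the holonomy algebra of an instanton is reduced to finitely many
derivatives of its curvature. Then these derivatives are reached, one direction
at a time, by oscillating variations of the metric. It follows that, for a
generic metric on a closed four-manifold, every instanton with full holonomy
algebra is regular. On simply connected manifolds the moduli spaces therefore
decompose by holonomy into manifolds, on which the remaining obstructions jump
in the expected codimension. Finally, all irreducible instantons are shown to be
regular there for semisimple groups of rank two and for coprime
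$PU(N)$-bundles. For general $PU(4)$-bundles this last statement is false.
\end{abstract}

\section{Introduction}
Most applications of instantons to four-manifolds begin by showing that the
moduli space is a manifold of the expected dimension. This holds near an
irreducible instanton $A$ if $A$ is regular, that is, if the linearized
anti-self-duality equation is surjective. The only parameter in the equation is
the Riemannian metric. In 1984 Freed and Uhlenbeck \cite{FU} proved that this
parameter suffices for $SU(2)$: on a closed simply connected four-manifold with
a generic metric, all irreducible instantons are regular. The same holds for
$SO(3)$ \cite[Section 4.3]{DK}.

Their proof depends on the size of the group. An obstruction that survives all
variations of the metric is a covariantly closed self-dual form $\Phi$ whose
values are pointwise orthogonal to those of the curvature $F$. In a
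three-dimensional Lie algebra, one of the two forms must then have rank at most
one, and this leads to a contradiction. Already in $\mathfrak{su}(3)$ both may
have the maximal rank three. The invariants of Kronheimer \cite{Kr} and of Daemi
and Xie \cite{DX} for bundles of higher rank are accordingly defined with
holonomy perturbations, which change the equation. For the unperturbed equation
there are vanishing theorems for special metrics \cite{AHS}. To our knowledge,
the generic metrics problem has remained open for every simple group of rank at
least two.

In this paper we solve it. On every closed connected oriented four-manifold $M$
we find a residual set of smooth metrics with the following properties.
\begin{enumerate}
\item For every compact Lie group $\G$, every instanton whose holonomy algebra
is the whole Lie algebra of $\G$ is regular (Theorem \ref{thm:generic}).
\item If $M$ is simply connected, every instanton is regular as a connection for
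its own holonomy group. The obstruction spaces in the remaining directions jump
along submanifolds of the expected codimension (Theorem \ref{thm:strat}).
\item If $M$ is simply connected, all irreducible instantons are regular for the
compact connected semisimple groups of rank at most two, such as $SU(3)$. The
same is true for all $PU(N)$-bundles satisfying Kronheimer's coprimality
condition (Theorem \ref{thm:irr}).
\end{enumerate}
In general, the hypothesis on the holonomy cannot be weakened to irreducibility.
On the elliptic surface $E(4)$ every generic metric admits an irreducible
$PU(4)$-instanton that is not regular (Proposition \ref{prop:example}).

Our strategy has a parallel in Fleischhack's stratification of the space of generalized
connections \cite{Fl}. There a chain condition shows that finitely many
holonomies determine the type of a connection. A prescribed type is then reached
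in finitely many steps, each of which changes the connection along one new loop
and preserves the earlier data. An instanton cannot be changed along a loop.
Here derivatives of the curvature play the role of
the holonomies, and each step changes the metric so as to add one new
complex null direction to a path. The reduction mapping in Corollary
\ref{cor:open} is modelled on that of \cite{Fl}.

Several further ideas are borrowed. Wendl \cite{We} showed for Cauchy--Riemann
operators that a pointwise orthogonality of this kind can be excluded by a
condition on jets (Petri's condition). He and Doan and Walpuski \cite{DW} derive
stratifications like ours from it. Rapid oscillations are used in genericity
proofs by Henry \cite{He}. Multiple linearization and parallel transport along
broken light rays are tools of inverse problems \cite{CLOP}. Our algebraic
lifting argument uses Johnson's differential structure on K\"ahler
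differentials \cite{Jo}.

We proceed in the following order. Section \ref{sec:finite} contains the
finiteness lemma. In Section \ref{sec:trans} we single out a residual set of
metrics for which differential identities survive formal deformations. Section
\ref{sec:ann}, the core of the paper, shows that for these metrics $\Phi$ is
orthogonal to all derivatives of the curvature. The three results above are
deduced in Sections \ref{sec:generic}, \ref{sec:strat} and \ref{sec:irr}.

\section{Preliminaries}
We collect the notation and some standard facts, for which we refer to
\cite{DK,KN}.
\begin{itemize}
\item $M$ is a closed connected oriented smooth four-manifold. $\Met$ is the
Baire space of its smooth Riemannian metrics with the $C^\infty$-topology.

\item The Hodge star $*$ of a metric $g$ splits the two-forms into
$\Lambda^+\oplus\Lambda^-$. Its derivative $\dot *_h$ in the direction of a
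symmetric tensor $h$ maps $\Lambda^-$ to $\Lambda^+$, and
\begin{equation}\label{eq:onto}
h\longmapsto\dot *_h|_{\Lambda^-}\in\Hom(\Lambda^-,\Lambda^+)
\quad\text{is pointwise surjective.}
\end{equation}

\item $\G$ is a second countable Lie group with Lie algebra $\fg$. It need not be
compact. $P$ is a principal $\G$-bundle over $M$ with adjoint bundle $\fg_P$.
There are countably many such bundles up to isomorphism.

\item An \textbf{instanton} is a smooth connection $A$ whose curvature $F$
satisfies $*F=-F$. For a real representation $V$ of $\G$, we write $H^i_A(V)$ for
the cohomology of the elliptic complex
\[
\Omega^0(V_P)\xrightarrow{d_A}\Omega^1(V_P)\xrightarrow{d_A^+}\Omega^+(V_P).
\]
$A$ is \textbf{regular} if $H^2_A(\fg)=0$. The dual of $H^2_A(\fg)$ is the space
of all $\Phi\in\Omega^+(\fg_P^*)$ with $d_A\Phi=0$. The pairing of $\fg^*$ with
$\fg$ gives a section $\langle\Phi\otimes F\rangle$ of
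$\Lambda^2\otimes\Lambda^2$.

\item Let $U\subseteq M$ be open and connected. By the Ambrose--Singer theorem,
the holonomy algebras of $A|_U$ form the smallest parallel subbundle
$\hol(A|_U)$ of $\fg_P|_U$ containing the values of $F$. We call $A$
\textbf{full} if $\hol(A)=\fg_P$. We call it \textbf{irreducible} if the
centralizer of its holonomy group is the center of $\G$. The latter is the
maximal type of \cite{Fl}.

\item A \textbf{curvature derivative} of order $k\geq0$ is a section
$\nabla_{Y_k}\cdots\nabla_{Y_1}\bigl(F(Y,Y')\bigr)$ of $\fg_P$. Here $Y,Y',Y_j$
are vector fields and $\nabla$ is the covariant derivative of $A$.
\end{itemize}

\section{Reducing the Holonomy to Finitely Many Derivatives}\label{sec:finite}
\subsection{Unique Continuation}
We first show that the holonomy algebra of an instanton can be seen on any open
set. For $SU(2)$ compare \cite[Lemma 4.3.21]{DK}, where the radial gauge is used
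as well.

\begin{lemma}\label{lem:uc}
If $A$ is an instanton and $U$ is open and connected, then
$\hol(A|_U)=\hol(A)|_U$.
\end{lemma}
\begin{proof}
\begin{enumerate}
\item Let $B_1$ be a coordinate ball and $B_\rho$, $0<\rho<1$, a concentric one.
Let $\fk\subseteq\fg$ be the holonomy algebra of $A|_{B_\rho}$ at the center. In
the radial gauge,
\begin{equation}\label{eq:radial}
A_j(x)=\int_0^1 t\,x^iF_{ij}(tx)\,dt .
\end{equation}
On $B_\rho$ the form $F$, and hence $A$, takes values in $\fk$. We claim that
this is true on $B_1$.

Let $\beta$ and $\psi$ be the images of $A$ and $F$ in $\fg/\fk$. We have
$dF=-[A\wedge F]$, and $\fk$ is a subalgebra. So $d\psi$ is a linear expression
in $\beta$ and $\psi$ with smooth coefficients. The same holds for $d^*\psi$,
because $*\psi=-\psi$. Put $q=|\psi|+|\partial\psi|$ and
$\Delta_0=g^{ij}\partial_i\partial_j$. Using \eqref{eq:radial} and its first
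derivatives, we get on compact subsets of $B_1$
\begin{equation}\label{eq:ineq}
|\Delta_0\psi(x)|\leq C\Bigl(q(x)+\int_\rho^1q(tx)\,dt\Bigr).
\end{equation}

\item Fix $\rho<\rho_1<\rho_2<1$ and let $\phi(x)=e^{-\mu|x|}$ with $\mu$ large.
The Carleman estimate \cite[Sections 8.3 and 8.6]{Ho} states that
\[
\tau^3\|e^{\tau\phi}v\|^2+\tau\|e^{\tau\phi}\partial v\|^2
\leq C\|e^{\tau\phi}\Delta_0v\|^2
\]
in $L^2$, for all large $\tau$ and all smooth $v$ supported in
$\rho/2<|x|<\rho_2$. Apply it to the components of $\psi$, multiplied by a
cutoff function that is supported in $B_{\rho_2}$ and equals $1$ on
$B_{\rho_1}$.

Let $N_\tau$ be the norm of $e^{\tau\phi}q$ in $L^2(B_{\rho_1})$. Since
$\phi(x)\leq\phi(tx)$, the integral in \eqref{eq:ineq} has weighted norm at most
$N_\tau\int_\rho^1t^{-2}dt$ there. Hence
\[
\tau N_\tau^2\leq CN_\tau^2+C\exp(2\tau e^{-\mu\rho_1}).
\]
Letting $\tau\to\infty$ gives $q=0$ on $B_{\rho_1}$. As $\rho_1$ was arbitrary,
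the claim follows. So $B_1$ and $B_\rho$ have the same holonomy algebra at the
center.

\item Any point of a coordinate ball can be made its center by changing the
chart. Therefore all coordinate balls containing a point have the same holonomy
algebra at that point. These algebras form a parallel subbundle over $M$ that
contains the values of $F$ and lies in $\hol(A)$. So it equals $\hol(A)$. Since
$U$ is a union of coordinate balls, the lemma follows.\qedhere
\end{enumerate}
\end{proof}

\subsection{Finiteness Lemma and Reduction Mapping}
The next lemma is our counterpart of the finiteness lemma for centralizers in
\cite{Fl}. Its first half is the classical argument on infinitesimal holonomy
\cite[Section II.10]{KN}.

\begin{lemma}\label{lem:finite}
For every instanton $A$ there are finitely many curvature derivatives
$s_1,\dots,s_d$ that form a frame of $\hol(A)$ over some non-empty open set.
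\end{lemma}
\begin{proof}
All curvature derivatives are sections of $\hol(A)$. Choose a point $x_0$ at
which the span of their values has the largest dimension $d$. Choose
$s_1,\dots,s_d$ independent at $x_0$. They stay independent on a connected
neighbourhood $U$. By maximality, the subbundle they span over $U$ contains
every curvature derivative. So it is parallel and contains the values of $F$.
It therefore contains $\hol(A|_U)$, which is $\hol(A)|_U$ by Lemma \ref{lem:uc}.
\end{proof}

\begin{corollary}\label{cor:open}
Every instanton $A$ has a $C^\infty$-neighbourhood in which the dimension of the
holonomy algebra is at least that of $A$. In particular, fullness is an open
condition on instantons.
\end{corollary}
\begin{proof}
Keep $x_0$ and the vector fields defining the $s_i$ fixed, and let the
connection vary. The reduction mapping $A'\mapsto(s_1(x_0),\dots,s_d(x_0))$ is
continuous, and linear independence is an open condition.
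\end{proof}

\section{Transcendental Metrics}\label{sec:trans}
Fix a countable dense set of points of $M$, called marked points, and an
oriented chart centered at each of them.

\begin{definition}
A metric $g$ is \textbf{transcendental} if at each marked point the numbers
$\partial^\alpha g_{ij}(0)$, for $i\leq j$ and all multi-indices $\alpha$, are
algebraically independent over $\Q$.
\end{definition}

The non-vanishing of one non-zero polynomial in these numbers is an open and
dense condition. There are countably many such conditions, so the transcendental
metrics are residual in $\Met$.

\subsection{A Ring of Formal Waves}
Let $K$ be the field of fractions of $\C[[x^1,\dots,x^4]]$, with the derivations
$\partial_1,\dots,\partial_4$. A ring homomorphism is called
\emph{differential} if it commutes with these four derivations. Smooth functions
near a marked point are mapped to $K$ by their Taylor series.

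Let $n\geq1$, and let $\xi_1,\dots,\xi_n$ be closed one-forms with coefficients
in $K$. Take indeterminates $\lambda$, $z$ and $y_{j\mu}$ for $1\leq j\leq n$,
$1\leq\mu\leq4$, and form the fields of Laurent series
\[
L=K(y)((z^{-1})),\qquad \cS=L((\lambda^{-1})).
\]
The $\partial_\mu$ act on the coefficients and annihilate the indeterminates.
Write $y_j=\sum_\mu y_{j\mu}dx^\mu$, $\xi_0=y_0=0$ and $[j]=\{1,\dots,j\}$. For
$I\subseteq[n]$ put
\[
\xi_I=\sum_{i\in I}(\xi_i-\xi_{i-1}),\qquad
\eta_I=\sum_{i\in I}(y_i-y_{i-1}).
\]
Thus $\xi_{[j]}=\xi_j$ and $\eta_{[j]}=y_j$.

\begin{definition}
Let $\eps_1,\dots,\eps_n$ be commuting symbols with $\eps_i^2=0$, and put
$\eps_I=\prod_{i\in I}\eps_i$. The \textbf{ring of formal waves} is
\[
R=K\oplus\fm,\qquad\fm=\bigoplus_{I\neq\emptyset}\cS\eps_I,
\]
with the derivations
$\partial_\mu(s\eps_I)=\bigl(\partial_\mu s+(\lambda\xi_{I,\mu}
+z\eta_{I,\mu})s\bigr)\eps_I$.
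\end{definition}

The derivations commute because $\xi_I$ and $\eta_I$ are closed. One may think
of $\eps_I$ as an infinitesimal multiple of $\exp\int(\lambda\xi_I+z\eta_I)$.
Let $\cD=K[\partial_1,\dots,\partial_4]$ be the ring of linear differential
operators.

\begin{lemma}\label{lem:inj}
For $I\neq\emptyset$, every non-zero $Q\in\cD$ acts bijectively on $\cS\eps_I$.
Consequently, $\cS\eps_I$ is an injective $\cD$-module.
\end{lemma}
\begin{proof}
$Q$ acts on the coefficient of $\eps_I$ as $Q(\partial+\lambda\xi_I+z\eta_I)$.
Write $Q(\partial+\lambda\xi_I)=\sum_{i=0}^d\lambda^iQ_i(\partial)$ with
$Q_i\in\cD$ and $Q_d\neq0$. The highest power of $z$ in
$Q_d(\partial+z\eta_I)$ has as its coefficient the principal symbol of $Q_d$ at
$\eta_I$. This is a non-zero element of $K(y)$, since the four components of
$\eta_I$ are algebraically independent over $K$. Solving order by order in $z$,
we see that $Q_d(\partial+z\eta_I)$ is bijective on $L$. Solving order by order
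in $\lambda$ gives the first assertion.

The Noetherian domain $\cD$ has a skew field of fractions $\mathcal Q$, which is
flat over $\cD$. By the first assertion, $\cS\eps_I$ is a vector space over
$\mathcal Q$. So the functor
$\Hom_\cD(-,\cS\eps_I)=\Hom_{\mathcal Q}(\mathcal Q\otimes_\cD-,\cS\eps_I)$
is exact.
\end{proof}

\subsection{Lifting of Identities}
\begin{proposition}\label{prop:lift}
Let $g$ be the Taylor series of a transcendental metric at a marked point. Let
$h_1,\dots,h_n$ be symmetric matrices over $K$. Then there is a $\C$-linear
differential ring homomorphism $\sigma:K\to R$ with
\[
\sigma\equiv\mathrm{id}\pmod\fm\qquad\text{and}\qquad
\sigma(g)=g+\sum_j\eps_jh_j .
\]
\end{proposition}
\begin{proof}
\begin{enumerate}
\item The series $\partial^\alpha g_{ij}$ are algebraically independent over
$\Q$, because their constant terms are. So the prescribed value of $\sigma(g)$
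defines a differential homomorphism on the $\Q$-algebra they generate. It sends
non-zero elements to units, since $\fm$ is nilpotent. Hence it extends to the
field of fractions $K_0\subseteq K$. We regard $R$ as a $K_0$-algebra by this
map.

\item Suppose we have a differential $K_0$-algebra homomorphism
$\sigma_j:K\to R/\fm^j$ lifting the identity $\sigma_1$. Let $B$ be the preimage
of $\sigma_j(K)$ in $R/\fm^{j+1}$. Then
\[
0\longrightarrow N\longrightarrow B\longrightarrow K\longrightarrow0,\qquad
N=\fm^j/\fm^{j+1}=\bigoplus_{|I|=j}\cS\eps_I,
\]
is an extension of differential $K_0$-algebras with $N^2=0$. The induced
$\cD$-module structure on $N$ is that of Lemma \ref{lem:inj}, because $\fm N=0$.

Field extensions in characteristic zero are formally smooth. Therefore the
conormal sequence
\[
0\longrightarrow N\longrightarrow K\otimes_B\Omega_{B/K_0}
\longrightarrow\Omega_{K/K_0}\longrightarrow0
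\]
is exact \cite[Theorems 25.2 and 26.9]{Ma}. As $\partial_\mu K_0\subseteq K_0$,
the rule
$\partial_\mu(b\,\mathrm db')=(\partial_\mu b)\,\mathrm db'
+b\,\mathrm d(\partial_\mu b')$
makes it a sequence of $\cD$-modules \cite{Jo}.

\item By Lemma \ref{lem:inj} the middle term has a $\cD$-linear retraction onto
$N$. Composing it with $\mathrm d$ gives a $K_0$-derivation $\delta:B\to N$ that
commutes with the $\partial_\mu$ and is the identity on $N$. Then
$\mathrm{id}-\delta$ is a differential $K_0$-algebra endomorphism of $B$ that
annihilates $N$. It induces a lift $\sigma_{j+1}:K\to B$ of $\sigma_j$. Put
$\sigma=\sigma_{n+1}$.

\item For $c\in\C$ we have $\partial_1(\sigma(c)-c)=0$. By Lemma \ref{lem:inj},
$\partial_1$ is injective on $\fm$. So $\sigma(c)=c$.\qedhere
\end{enumerate}
\end{proof}

\section{Annihilation Theorem}\label{sec:ann}
The following theorem takes the place of the rank argument of Freed and
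Uhlenbeck.

\begin{theorem}\label{thm:ann}
Let $g$ be transcendental and let $A$ be an instanton. Suppose that
$\Phi\in\Omega^+(\fg_P^*)$ satisfies
\[
d_A\Phi=0\qquad\text{and}\qquad\langle\Phi\otimes F\rangle=0 .
\]
Then $\langle\Phi,s\rangle=0$ for every curvature derivative $s$.
\end{theorem}

\subsection{The Idea}
By Proposition \ref{prop:lift}, the identity $\langle\Phi\otimes F\rangle=0$
survives when formal waves are added to the metric. Take a wave whose frequency
$\xi_1$ is a complex null covector. It is in resonance with the Bianchi identity
and creates a curvature wave that is larger by a factor $\lambda$. The amplitude
of this wave is obtained by transporting a component of $F$ along $\xi_1$.

A second metric wave, of frequency $\xi_2-\xi_1$, turns the curvature wave into
another null direction $\xi_2$ and gains another factor $\lambda$. It does not
affect the wave already constructed. After $n$ steps, the highest power of
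$\lambda$ describes transport along a broken null path with $n$ legs. All
nonlinear terms are of lower order. So $\Phi$ annihilates the transported
curvature, and expanding in $z^{-1}$ yields the derivatives along the legs.

\subsection{The Transport Equation}
We work with forms over $K$ and extend the metric bilinearly. Let $\xi$ be a
non-zero one-form and $Y$ its dual vector field.
\begin{itemize}
\item If $|\xi|^2\neq0$, then multiplication by $\xi$ is injective on
$\Lambda^\pm$. Indeed, $\xi\wedge\omega=0$ and $*\omega=\pm\omega$ imply
$\iota_Y\omega=0$, and hence $|\xi|^2\omega=0$.

\item Let $|\xi|^2=0$. There is an orthonormal coframe over $K\supseteq\C$. So
Witt's theorem gives a basis $\xi,\xi',e^+,e^-$ whose only non-zero scalar
products are $(\xi,\xi')=(e^+,e^-)=1$. After exchanging $e^+$ and $e^-$ if
necessary, $\Lambda^\pm$ has the basis
\[
\omega^\pm:=\xi\wedge e^\pm,\qquad\xi'\wedge e^\mp,\qquad
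\xi\wedge\xi'\pm e^+\wedge e^- .
\]
We read off that the kernel of multiplication by $\xi$ on $\Lambda^\pm$ is
spanned by $\omega^\pm$, and that
\begin{equation}\label{eq:poly}
\omega^+\wedge\Theta=0\iff\xi\wedge\iota_Y\Theta=0
\qquad\text{for }\Theta\in\Lambda^+.
\end{equation}
With $\nu=e^+\wedge\xi'\wedge\omega^-\neq0$, we have
$e^+\wedge\beta\wedge\omega^-=\beta(Y)\,\nu$ for every one-form $\beta$. Define
$b\in K$ by $e^+\wedge d\omega^-=b\,\nu$.
\end{itemize}

Now assume that $\xi_1,\dots,\xi_n$ are closed, null and non-zero. Denote the
corresponding objects by $Y_j,e_j^\pm,\omega_j^\pm,\nu_j,b_j$. Put
\[
w_j=y_j(Y_j),\qquad T_j=zw_j+\nabla_{Y_j}+b_j .
\]
The $w_j$ are non-zero linear forms in disjoint sets of indeterminates, so they
are algebraically independent over $K$. On $\fg\otimes L$ and $\fg^*\otimes L$,
the operator $T_j$ has the inverse
\begin{equation}\label{eq:inverse}
T_j^{-1}=\sum_{m\geq0}(-1)^mz^{-m-1}
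\bigl(w_j^{-1}(\nabla_{Y_j}+b_j)\bigr)^mw_j^{-1}.
\end{equation}

For a form $\Psi$ with coefficients in $\cS$, let $\deg\Psi$ be its degree in
$\lambda$ and $[\Psi]_N$ the coefficient of $\lambda^N$. On the coefficient of
$\eps_I$, the operator $d_A$ acts as
\[
d_I\Psi=\lambda\xi_I\wedge\Psi+z\eta_I\wedge\Psi+d_A\Psi .
\]

\begin{lemma}\label{lem:transport}
Let $\Psi$ be a two-form with values in $\fg\otimes\cS$ or $\fg^*\otimes\cS$.
Suppose that
\[
\deg\Psi\leq N,\qquad\deg\Psi^+\leq N-1,\qquad\deg d_I\Psi\leq N-1 .
\]
\begin{enumerate}
\item If $|\xi_I|^2\neq0$, then $[\Psi]_N=0$.
\item If $I=[j]$ with $j\geq1$, then $[\Psi]_N=u\,\omega_j^-$, where
$(T_ju)\,\nu_j=\omega_j^+\wedge[\Psi^+]_{N-1}$. In particular, $[\Psi]_N=0$ if
$\deg\Psi^+\leq N-2$.
\end{enumerate}
The same holds with $+$ and $-$ exchanged throughout, including the definitions
of $\nu_j$ and $b_j$.
\end{lemma}
\begin{proof}
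The form $[\Psi]_N$ is anti-self-dual, and the coefficient of $\lambda^{N+1}$ in
$d_I\Psi$ gives $\xi_I\wedge[\Psi]_N=0$. This proves the first assertion and the
form of $[\Psi]_N$ in the second. The coefficient of $\lambda^N$ gives
\[
\xi_j\wedge[\Psi]_{N-1}+zy_j\wedge u\,\omega_j^-+d_A(u\,\omega_j^-)=0 .
\]
Multiply from the left by $e_j^+$. The first term becomes
$-\omega_j^+\wedge[\Psi^+]_{N-1}$, and the other two add up to $(T_ju)\,\nu_j$.
\end{proof}

\subsection{The Proof}
\begin{proof}[Proof of Theorem \ref{thm:ann}]
Assume that the assertion fails. Let $k\geq1$ be the least order of a curvature
derivative $s$ with $\langle\Phi,s\rangle\not\equiv0$.
\begin{enumerate}
\item \emph{Choice of a point.}

Choose a marked point at which $\langle\Phi,s\rangle\neq0$, and trivialize $P$
near it. For each coordinate component $u_0$ of $F$, the self-dual form
\[
\Theta(Y_1,\dots,Y_k)=\langle\Phi,\nabla_{Y_k}\cdots\nabla_{Y_1}u_0\rangle
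\]
is tensorial in the $Y_j$, by the minimality of $k$. By the Leibniz rule we can
choose $u_0$ so that $\Theta\neq0$ at the marked point. From now on we replace
all objects by their Taylor series there. Put $n=k+1$.

\item \emph{Choice of the frequencies.}

Let $\mathcal C\subset\C^4$ be the cone of null covectors at the origin. It is
irreducible and spans $\C^4$. We choose
$(\xi_1(0),\dots,\xi_n(0))\in\mathcal C^n$ such that, at the origin,
\begin{enumerate}
\item[(a)] $\xi_I(\partial_1)\neq0$ for all $I\neq\emptyset$;
\item[(b)] $|\xi_I|^2\neq0$ for all $I\neq\emptyset$ not of the form $[j]$;
\item[(c)] $\xi_n\wedge\iota_{Y_n}\Theta(Y_1,\dots,Y_k)\neq0$.
\end{enumerate}
These are finitely many Zariski open conditions on an irreducible variety. So it
suffices to satisfy each of them separately. This is clear for (a). In (b), at
least two of the $\xi_j$ occur in $\xi_I$ with non-zero coefficient. Take two of
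them non-orthogonal and all others zero. For (c), first arrange that
$\Theta(Y_1,\dots,Y_k)\neq0$. The forms $\omega^+$ belonging to the null
covectors span $\Lambda^+\otimes\C$, since this is an irreducible
$SO(4)$-module. So \eqref{eq:poly} provides $\xi_n(0)$.

Next choose $S_j\in\C[[x]]$ with $|dS_j|^2=0$ and $dS_j(0)=\xi_j(0)$. This is
possible by the formal Cauchy--Kovalevskaya theorem: as $\xi_j(0)\neq0$, the
equation can be solved for one partial derivative of $S_j$. Let $R$ be the ring
of formal waves for $\xi_j=dS_j$.

\item \emph{Deformation of the metric.}

Let $\ell_1$ be the coordinate functional on $\Lambda^-$ with $\ell_1(F)=u_0$.
For $j\geq2$ choose a $K$-linear functional $\ell_j$ with
$\ell_j(\omega_{j-1}^-)=1$. By \eqref{eq:onto} there are symmetric matrices
$h_j$ over $K$ with
\begin{equation}\label{eq:h}
-\tfrac12\,\omega_j^+\wedge\dot *_{h_j}\alpha=\ell_j(\alpha)\,\nu_j
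\qquad\text{for all }\alpha\in\Lambda^- .
\end{equation}
Take $\sigma$ from Proposition \ref{prop:lift} and apply it to the components of
$*$, $A$ and $\Phi$. We obtain
\[
\tilde*=\sum_I *_I\,\eps_I,\qquad
\tilde A=A+\sum_{I\neq\emptyset}a_I\eps_I,\qquad
\tilde\Phi=\sum_I\Phi_I\eps_I .
\]
Let $\tilde F=\sum_IF_I\eps_I$ be the curvature of $\tilde A$. The terms with
$I=\emptyset$ are the original objects.

The entries of $*$ are polynomials in $g^{-1}$ and $\sqrt{\det g}$. An inverse
or a square root of a unit of $R$ is determined by its residue modulo $\fm$. So
$\tilde*$ is the Taylor expansion in the $\eps_j$ of the star of
$g+\sum\eps_jh_j$. In particular, all $*_I$ have entries in $K$, and
$*_{\{j\}}=\dot *_{h_j}$. Since $\sigma$ is a $\C$-linear differential
homomorphism,
\begin{equation}\label{eq:system}
\tilde*\tilde F=-\tilde F,\quad\tilde*\tilde\Phi=\tilde\Phi,\quad
d_{\tilde A}\tilde F=0,\quad d_{\tilde A}\tilde\Phi=0,\quad
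\langle\tilde\Phi\otimes\tilde F\rangle=0 .
\end{equation}

\item \emph{Gauge fixing.}

Let $\chi\in\fg\otimes\cS\eps_I$ with $I\neq\emptyset$. Since $\eps_I^2=0$, the
substitution $\tilde A\mapsto\tilde A-d_{\tilde A}\chi$,
$\tilde\Phi\mapsto\tilde\Phi+\chi\cdot\tilde\Phi$ preserves \eqref{eq:system}.
It changes $a_J$ only for $J\supseteq I$. By (a), $\nabla_{\partial_1}$ is
bijective on $\fg\otimes\cS\eps_I$ and raises the degree by exactly one. By
induction on $|I|$ we may therefore assume that $a_I(\partial_1)=0$ for all $I$.
Then
$F_I(\partial_1,\partial_\mu)\eps_I=\nabla_{\partial_1}(a_I(\partial_\mu)\eps_I)$,
and so
\begin{equation}\label{eq:a}
\deg a_I\leq\deg F_I-1 .
\end{equation}

\item \emph{Degree bounds.}

For $I\neq\emptyset$, the first four equations in \eqref{eq:system} read
\begin{align}
2F_I^+&=-\sum_J *_JF_{I\setminus J},&
d_IF_I&=-\sum_J[a_J\wedge F_{I\setminus J}],\label{eq:F}\\
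2\Phi_I^-&=\sum_J *_J\Phi_{I\setminus J},&
d_I\Phi_I&=-\sum_J a_J\wedge\Phi_{I\setminus J}.\label{eq:Phi}
\end{align}
Here $J$ runs over the non-empty subsets of $I$, the signs $\pm$ refer to $g$,
and $a_J$ acts on $\Phi_{I\setminus J}$ by the coadjoint representation.

Let $r(I)$ be the largest $j\geq0$ with $[j]\subseteq I$. Put $r'(I)=j-1$ if
$I=[j]$, and $r'(I)=r(I)$ otherwise. Every proper subset $J$ of $I$ has
$r(J)\leq r'(I)$. If $J$ is also non-empty, then
\begin{equation}\label{eq:r}
r(J)+r(I\setminus J)\leq r'(I),
\end{equation}
because at most one of the two sets contains $1$. We claim that
\begin{equation}\label{eq:deg}
\deg F_I\leq r(I)\qquad\text{and}\qquad\deg\Phi_I\leq r(I).
\end{equation}

This holds for $I=\emptyset$. Assume it for all proper subsets of $I$. Then
$F_I^+$ and $\Phi_I^-$ have degree at most $r'(I)$. By \eqref{eq:a},
\eqref{eq:F} and \eqref{eq:r},
\[
\deg d_IF_I\leq\max\{\deg F_I,r'(I)\}-1 .
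\]
Suppose that $N=\deg F_I>r(I)$. If $I$ is not of the form $[j]$, then (b) and
the first part of Lemma \ref{lem:transport} give $[F_I]_N=0$. If $I=[j]$, then
$\deg F_I^+\leq j-1\leq N-2$, and the second part gives the same. This
contradiction proves the bound for $F_I$. Now \eqref{eq:a}, \eqref{eq:Phi} and
\eqref{eq:r} give $\deg d_I\Phi_I\leq r(I)-1$. The same argument with the signs
exchanged proves the bound for $\Phi_I$.

\item \emph{The leading terms.}

By the bounds just obtained, Lemma \ref{lem:transport} applies to $F_{[j]}$ with
$N=j$. With the signs exchanged, it applies to $\Phi_{[n]}$ with $N=n$. Thus
\[
[F_{[j]}]_j=u_j\,\omega_j^-\quad(1\leq j\leq n),\qquad
[\Phi_{[n]}]_n=v\,\omega_n^+
\]
for some $u_j\in\fg\otimes L$ and $v\in\fg^*\otimes L$. The only proper subset
of $[j]$ with $r\geq j-1$ is $[j-1]$. So \eqref{eq:F} yields
\[
[F_{[j]}^+]_{j-1}=-\tfrac12\,\dot *_{h_j}[F_{[j-1]}]_{j-1}.
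\]
By Lemma \ref{lem:transport} and \eqref{eq:h}, $T_ju_j=u_{j-1}$ for
$1\leq j\leq n$. Hence
\begin{equation}\label{eq:un}
u_n=T_n^{-1}\cdots T_1^{-1}u_0 .
\end{equation}

\item \emph{The contradiction.}

Take the coefficient of $\lambda^n\eps_{[n]}$ in the last equation of
\eqref{eq:system}. By \eqref{eq:r} and \eqref{eq:deg} only two terms
contribute:
\[
\langle\Phi,u_n\rangle\otimes\omega_n^-
+\omega_n^+\otimes\langle v,F\rangle=0 .
\]
Multiply the first tensor factor by $\omega_n^+$. As
$\omega_n^+\wedge\omega_n^+=0$, we get
$\omega_n^+\wedge\langle\Phi,u_n\rangle=0$.

Insert \eqref{eq:inverse} and \eqref{eq:un}, and take the coefficient of
$z^{-n-k}$. A term in which some $b_j$ occurs, or some $w_j$ is differentiated,
contains fewer than $k$ derivatives of $u_0$. It is annihilated by $\Phi$. What
remains is
\[
\sum_{m_1+\dots+m_n=k}\ \prod_{j=1}^nw_j^{-m_j-1}\;
\omega_n^+\wedge\bigl\langle\Phi,
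\nabla_{Y_n}^{m_n}\cdots\nabla_{Y_1}^{m_1}u_0\bigr\rangle=0 .
\]
The $w_j$ are algebraically independent over $K$, so each summand vanishes. For
$(m_1,\dots,m_n)=(1,\dots,1,0)$ this says
$\omega_n^+\wedge\Theta(Y_1,\dots,Y_k)=0$. By \eqref{eq:poly}, that contradicts
(c).\qedhere
\end{enumerate}
\end{proof}

\section{Generic Metrics Theorem}\label{sec:generic}
We can now prove our main result.

\begin{theorem}\label{thm:generic}
For every Lie group $\G$ there is a residual set of metrics in $\Met$ for which
every full instanton on every principal $\G$-bundle over $M$ is regular.
\end{theorem}
\begin{proof}
It suffices to treat one bundle $P$. Let $\mathcal Z$ be the set of pairs
$(g,A)$ such that $g$ is transcendental and $A$ is a full instanton for $g$. Fix
$(g_0,A_0)\in\mathcal Z$.
\begin{enumerate}
\item \emph{The forms $\dot *_hF$ span $H^2_{A_0}(\fg)$.}

Let $\Phi$ be an element of the dual space that annihilates all of them. By
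\eqref{eq:onto}, $\langle\Phi\otimes F\rangle=0$. By Theorem \ref{thm:ann} and
Lemma \ref{lem:finite}, $\Phi$ vanishes on a non-empty open set. The equations
$d_{A_0}\Phi=0$ and $*\Phi=\Phi$ give
$|\Delta_0\Phi|\leq C(|\Phi|+|\partial\Phi|)$ in local trivializations. So
$\Phi=0$ by Aronszajn's unique continuation theorem \cite{Ar}.

\item \emph{Reduction to finite dimensions.}

Choose any fibre metric on $\fg_P$. By the implicit function theorem, every
connection near $A_0$ is gauge equivalent to some $A_0+a$ with $d_{A_0}^*a=0$ and
$a$ small in $L^2_3$. For such $a$ put
\[
f(g,a)=\pi^+_{g_0}\pi^+_gF_{A_0+a}\in L^2_2,
\]
where $\pi_g^+$ is the self-dual projection for $g$. This map is smooth for the
$C^3$-norm on metrics. Its zeros are the solutions of the anti-self-duality
equation for $g$. Its derivative in $a$ at $(g_0,0)$ is Fredholm, with kernel
$H^1_{A_0}(\fg)$ and cokernel $H^2_{A_0}(\fg)$.

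The Kuranishi reduction \cite[Section 4.2]{DK} now gives an open neighbourhood
$\mathcal V$ of $g_0$, a closed ball $D\subseteq H^1_{A_0}(\fg)$ around $0$ and a
smooth map
\[
\kappa:\mathcal V\times D\longrightarrow H^2_{A_0}(\fg).
\]
Small zeros of $f(g,\cdot)$ correspond to zeros of $\kappa(g,\cdot)$, and the two
derivatives have isomorphic cokernels. By the first step, the derivative of
$\kappa$ at $(g_0,0)$ is onto along a finite-dimensional space $E$ of variations
of the metric. After shrinking, this holds on all of $\mathcal V\times D$.

\item \emph{Sard's theorem.}

Let $\mathcal N$ be the set of all $g\in\mathcal V$ for which $\kappa(g,\cdot)$
has a zero with non-surjective derivative. It is closed in $\mathcal V$, because
$D$ is compact. By Sard's theorem it meets each affine space $g+E$ in a null
set. So it is nowhere dense. Thus $(g_0,A_0)$ has a neighbourhood in
$\mathcal Z$ in which $A$ is regular whenever $g\notin\mathcal N$.

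\item $\mathcal Z$ is second countable, so countably many of these
neighbourhoods cover it. Remove the corresponding sets $\mathcal N$ from the set
of transcendental metrics. The remaining set is residual and has the required
property.\qedhere
\end{enumerate}
\end{proof}

Up to isomorphism there are countably many groups $\HH\ltimes W$, where $\HH$ is
a compact Lie group and $W$ is a finite-dimensional real representation,
possibly zero. So the following metrics still form a residual set.

\begin{definition}
A metric is \textbf{generic} if the conclusion of Theorem \ref{thm:generic}
holds for all these groups.
\end{definition}

\section{Stratification by Holonomy}\label{sec:strat}
In this section and the next, $M$ is simply connected, $\G$ is compact and the
metric is generic. All holonomy groups are then connected.

\begin{lemma}
The holonomy group $\HH\subseteq\G$ of an instanton is compact.
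\end{lemma}
\begin{proof}
The connection reduces to the closure $\overline\HH$, and the dense connected
Lie subgroup $\HH$ contains $[\overline\HH,\overline\HH]$. Let $T$ be the torus
$\overline\HH/[\overline\HH,\overline\HH]$. The induced $T$-connection has
harmonic curvature $F_T$. So a linear form $\ell$ annihilates its holonomy
algebra if and only if $\ell(F_T)$ is exact. This is a rational condition on
$\ell$, by the integrality of Chern classes. Hence the image of $\HH$ in $T$ is a
subtorus. It is dense, so $\HH=\overline\HH$.
\end{proof}

For a compact connected group $\HH$ and an $\HH$-bundle $Q$, let $\Mf(Q)$ be the
set of gauge classes of full instantons on $Q$. By the lemma, the moduli space
of instantons on $P$ is the union of the images of the sets $\Mf(Q)$, where $Q$
runs through the reductions of $P$ to closed connected subgroups. Up to
conjugation and isomorphism there are countably many of these. For
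$[A]\in\Mf(Q)$, the space $H^2_A(\fg)$ splits according to the decomposition of
$\fg$ under $\HH$. A trivial summand contributes the space of self-dual harmonic
forms. The next theorem describes the other summands.

\begin{theorem}\label{thm:strat}
Let $V_1,\dots,V_s$ be pairwise non-isomorphic non-trivial irreducible real
representations of $\HH$, and put $\Bbbk_i=\End_\HH(V_i)$.
\begin{enumerate}
\item $\Mf(Q)$ is a smooth manifold. At each of its points $H^2_A(\fh)=0$, and
the tangent space is $H^1_A(\fh)$.
\item For $[A]\in\Mf(Q)$ the map
\[
H^1_A(\fh)\longrightarrow
\bigoplus_i\Hom_{\Bbbk_i}\bigl(H^1_A(V_i),H^2_A(V_i)\bigr),\qquad
[b]\longmapsto\bigl([a]\mapsto[(b\wedge a)^+]\bigr),
\]
is surjective.
\item The subset of $\Mf(Q)$ on which $\dim_{\Bbbk_i}H^1_A(V_i)=p_i$ and
$\dim_{\Bbbk_i}H^2_A(V_i)=q_i$ for all $i$ is empty or a submanifold of
codimension $\sum_ip_iq_i\dim_\R\Bbbk_i$.
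\end{enumerate}
\end{theorem}
\begin{proof}
\begin{enumerate}
\item Full instantons form an open set by Corollary \ref{cor:open}, and they are
regular. Their stabilizer is the center of $\HH$, which acts trivially on all
connections. So the Kuranishi model is an open subset of $H^1_A(\fh)$.

\item Choose one-forms representing a $\Bbbk_i$-basis of $H^1_A(V_i)$ for each
$i$. Combine them into one form $a$ with values in $W=\bigoplus_iV_i^{p_i}$,
where $p_i=\dim_{\Bbbk_i}H^1_A(V_i)$. Then $\hat A=A+a$ is a connection with
structure group $\HH\ltimes W$. Its curvature is $F+d_Aa$, so it is an
instanton.

We show that $\hat A$ is full. Its holonomy algebra $\hat\fh$ projects onto
$\fh$. So $\hat\fh\cap W$ is a submodule of $W$. If it is proper, it is
annihilated by some non-zero $\HH$-map $\pi:W\to V_i$. The holonomy algebra of
$A+\pi a$ is then the graph of a cocycle $\fh\to V_i$. This cocycle is a
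coboundary, because $\fh$ is reductive and $V_i$ is irreducible and non-trivial.
So the holonomy group of $A+\pi a$, which is connected, fixes a point of the
affine space $V_i$. Parallel transport of this point gives a section $t$ with
$d_At+\pi a=0$. But $\pi a$ is a non-trivial $\Bbbk_i$-linear combination of the
chosen basis. This is a contradiction.

Since the metric is generic, the operator
\[
d_{\hat A}^+(b,c)=\bigl(d_A^+b,\ d_A^+c+(b\wedge a)^+\bigr)
\]
is onto. Hence every class in $H^2_A(W)$ has the form $[(b\wedge a)^+]$ with
$d_A^+b=0$. This is the assertion.

\item Since $H^0_A(V_i)=0$, the $\Bbbk_i$-linear Fredholm operator
$d_A^*\oplus d_A^+$ has kernel $H^1_A(V_i)$ and cokernel $H^2_A(V_i)$. The
$\Bbbk_i$-linear Fredholm operators with given dimensions of kernel and cokernel
form a submanifold with normal space $\Hom_{\Bbbk_i}(\ker,\operatorname{coker})$
(see \cite{DW}). The normal derivative of our family of operators is the map in
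the second assertion. So the family is transverse to the product of these
submanifolds.\qedhere
\end{enumerate}
\end{proof}

\section{Irreducible Instantons}\label{sec:irr}
We return to the original formulation of Freed and Uhlenbeck. A $PU(N)$-bundle
is called \textbf{coprime} if its characteristic class in $H^2(M;\Z_N)$ maps
$H_2(M;\Z)$ onto $\Z_N$. This is the condition used in \cite{Kr}.

\begin{theorem}\label{thm:irr}
Let $M$ be simply connected with a generic metric, and let $\G$ be compact,
connected and semisimple. An irreducible instanton on $P$ is regular in each of
the following cases:
\begin{enumerate}
\item all simple ideals of its holonomy algebra are of type $A$, $D$ or $E$;
\item $\G$ has rank at most two;
\item $\G=PU(N)$ and $P$ is coprime.
\end{enumerate}
\end{theorem}

Neither the bound on the rank nor the coprimality can be dropped.

\begin{proposition}\label{prop:example}
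For every generic metric on the simply connected elliptic surface $E(4)$ there
is an irreducible $PU(4)$-instanton $A$ with $\dim H^2_A(\fg)\geq4$.
\end{proposition}

Both proofs use the index formula \cite{AHS,DK}. With $c=1+b^+(M)$ it reads
\begin{equation}\label{eq:index}
\ind V:=\dim H^1_A(V)-\dim H^0_A(V)-\dim H^2_A(V)=-2p_1(V_Q)-c\dim V .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:irr}]
Let $\HH$ be the holonomy group. Its centralizer is the finite center of $\G$.
Therefore $\HH$ is semisimple, its center acts trivially on $\fg$, and $\fg$ has
no trivial summand.
\begin{enumerate}
\item Let $V$ be an irreducible summand of $\fg$. We show that $H^2_A(V)=0$.
Replace $\HH$ by its image in $GL(V)$. Then all simple ideals $\fh_j$ of $\fh$
act non-trivially. The Casimir operator of $\fh_j$, normalized to be $1$ on
$\fh_j$, acts on $V$ by a scalar $C_j$.

As an $\fh_j$-module, $V\otimes\C$ has a summand whose highest weight $\mu$ is a
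non-zero element of the root lattice. In types $A$, $D$, $E$ the highest root
$\theta$ is the least non-zero dominant element of that lattice. So
$\mu\geq\theta$. It follows that $C_j\geq1$ and that all roots are weights. If
$\mu\neq\theta$, the Weyl orbit of $\mu$ supplies at least
$\operatorname{rank}\fh_j$ further weights. In either case,
$\dim V\geq\dim\fh_j$.

Write $\ind\fh_j=(x_j-c)\dim\fh_j$. Since $H^0_A(\fh)=H^2_A(\fh)=0$, we have
$x_j\geq c>0$. On $\fh_j$, the trace form of $V$ is $C_j\dim V/\dim\fh_j$ times
the Killing form. So Chern--Weil theory and \eqref{eq:index} give
\[
\ind V=\Bigl(\sum_jC_jx_j-c\Bigr)\dim V
\geq\sum_j(x_j-c)\dim\fh_j=\dim H^1_A(\fh).
\]
If $H^2_A(V)$ were non-zero, the second part of Theorem \ref{thm:strat} would
give
\[
\dim H^1_A(\fh)\geq\dim H^1_A(V)>\ind V,
\]
a contradiction.

\item If the first case does not apply, then $\fh$ is of type $B_2$ or $G_2$. Its
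root system is a subsystem of that of $\fg$, which has rank two. This forces
$\fh=\fg$, so the instanton is full.

\item The universal cover $\tilde\HH=\prod_j\tilde\HH_j$, with simple factors
$\tilde\HH_j$, acts on $\C^N$. It acts irreducibly, since the centralizer of
$\HH$ is finite. So $\C^N=\bigotimes_jW_j$ with non-trivial irreducible
representations $W_j$. The center of $\tilde\HH_j$ acts on $W_j$ by a group of
scalars of some order $n_j$. These scalars have determinant one, so $n_j$ divides
$\dim W_j$.

The characteristic class of $P$ comes from $H^2(M;\pi_1\HH)$. By coprimality,
$\pi_1\HH\to\Z_N$ is onto. Hence the center of $\tilde\HH$ acts by all $N$-th
roots of unity, and
\[
N\leq\prod_jn_j\leq\prod_j\dim W_j=N .
\]
So $\dim W_j=n_j$ for all $j$. A simple group that is not of type $A$, $D$ or $E$
has center of order at most two and no non-trivial representation of dimension
at most two. Thus the first case applies.\qedhere
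\end{enumerate}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:example}]
\begin{enumerate}
\item For $E(4)$ we have $b^+=7$, so $c=8$. Let $f$ be the fibre class, which is
primitive with $f^2=0$, and let $q$ be the intersection form. Up to sign, the
Donaldson series for $SO(3)$-bundles with $w_2=f\bmod2$ is $\exp(q/2)\sinh^2f$
\cite{FS,KM}. Its terms of degree $4$ and $8$ are non-zero. They belong to the
bundles with $p_1=-16$ and $p_1=-20$.

Since $w_2\neq0$, there are no flat connections with this $w_2$. By Theorem
\ref{thm:strat} and $b^+>0$, no instanton has holonomy $SO(2)$. So all
instantons with this $w_2$ are full and regular, and the invariants are computed
from the moduli spaces of our metric. Hence both bundles carry full instantons.

\item The two bundles have the same $w_2$, so their product lifts to an
$SO(4)$-bundle $Q$. Its vector bundle has $p_1=(-16-20)/2=-18$. The product
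connection is full. Otherwise its holonomy in $SO(3)\times SO(3)$ would be the
graph of an automorphism, and the two bundles would be isomorphic. So
$\Mf(Q)\neq\emptyset$.

By \eqref{eq:index}, $\ind\R^4=36-32=4$. By Theorem \ref{thm:strat}, the locus
where $H^2_A(\R^4)\neq0$ is a countable union of submanifolds of positive
codimension. Choose $A_0$ outside it.

\item Regard $A_0$ as an $SO(5)$-instanton. It is regular, since
$\mathfrak{so}(5)=\mathfrak{so}(4)\oplus\R^4$. So the nearby instantons in its
Coulomb slice form a manifold with tangent space
$H^1_{A_0}(\mathfrak{so}(4))\oplus H^1_{A_0}(\R^4)$. The stabilizer $\Z_2$ of
$A_0$ acts by $-1$ on the second summand, which is four-dimensional. By the
slice theorem and elliptic regularity, there are instantons $A$ with trivial
stabilizer arbitrarily $C^\infty$-close to $A_0$.

By Corollary \ref{cor:open} their holonomy groups have dimension at least six.
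The only proper connected subgroups of $SO(5)$ of dimension at least six are the
conjugates of $SO(4)$, and these have non-trivial centralizer. So $A$ has
holonomy $SO(5)$.

\item Extend the structure group to $SO(6)/\{\pm1\}\cong PU(4)$. The centralizer
of $SO(5)$ in this group is trivial, so $A$ is irreducible. We have
$\mathfrak{so}(6)=\mathfrak{so}(5)\oplus\R^5$ and $\ind\R^5=36-40=-4$. Since
$H^0_A(\R^5)=0$, it follows that $\dim H^2_A(\R^5)\geq4$.\qedhere
\end{enumerate}
\end{proof}

\section{Summary and Discussion}
We have shown that varying the metric is enough to make full instantons regular,
whatever the structure group. As in \cite{Fl}, a statement about the whole
holonomy was first reduced to finitely many data, and these were then reached
one at a time. The argument never used an invariant scalar product on the Lie
algebra. This allowed us to apply it to the non-compact groups $\HH\ltimes W$,
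and so to control the directions normal to the holonomy strata as well.

For $SU(2)$ on a simply connected manifold, full and irreducible instantons are
the same. In higher rank the two notions differ, and Proposition
\ref{prop:example} shows that the general theorem has to refer to the holonomy.
Its centralizer, which determines the gauge orbit type, is not enough.

We close with three questions that we have not treated.
\begin{itemize}
\item \emph{Fundamental group}

Theorem \ref{thm:generic} holds for every $M$, but Sections \ref{sec:strat} and
\ref{sec:irr} assume that $M$ is simply connected. In general $\fg_P$ can have
non-trivial flat summands, which the metric does not move. What is the right
form of Theorem \ref{thm:strat} then?

\item \emph{Families of metrics}

Cobordism arguments use paths of metrics, and a non-constant path does not stay
transcendental. Do the metrics violating the conclusion of Theorem
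\ref{thm:ann} form a set of infinite codimension?

\item \emph{Jumping loci}

Theorem \ref{thm:strat} determines their codimension. Which of them are
non-empty for every generic metric?
\end{itemize}

\end{document}
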